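\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\title[Exponential growth for smooth half-waves]{Exponential growth of Sobolev norms for smooth solutions of the cubic half-wave equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the defocusing cubic half-wave equation on the circle has smooth solutions whose $H^s$ norms grow at least exponentially, for every $s>1/2$. The initial datum can be a sum of two Fourier modes. The phenomenon is stable: in an $H^{1/2}$-open subset of a symmetry class, every smooth datum gives such a solution once one phase is adjusted. For the focusing equation we obtain exponential growth for all positive times from arbitrarily small analytic data. For the defocusing equation, analytic data of size $\eps$ reach size $e^{c/\eps}$. Unbounded orbits on the circle were previously known only for data of regularity below $H^{3/2}$.
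\end{abstract}

\maketitle

\section{Introduction}

We consider the cubic half-wave equation on $\T=\R/2\pi\Z$,
\begin{equation}\label{HW}
i\partial_tu=|D|u\pm|u|^2u,
\end{equation}
where $+$ is the defocusing sign and $-$ the focusing sign. The measure on $\T$ is normalized, and $\|u\|_{H^s}^2=\sum_n(1+|n|)^{2s}|\hat u(n)|^2$.

The conservation laws bound the $H^{1/2}$ norm in the defocusing case. They also do so in the focusing case if the mass is small, because $\|u\|_{L^4}^4\le C\|u\|_{L^2}^2\|u\|_{H^{1/2}}^2$. In both cases the Brezis--Gallou\"et argument shows that smooth data have global smooth solutions; see \cite{BG} and \cite[Proposition 1]{GG12}. These depend continuously on the data in $H^1$, locally uniformly in time.

The basic question is whether a smooth solution can send energy to arbitrarily high frequencies, and how fast. This is the analogue for \eqref{HW} of Bourgain's problem \cite{Bo}.

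\subsection*{Previous results}
G\'erard and Grellier \cite{GG12} and Pocovnicu \cite{Po} showed that solutions with data of size $\eps$ and nonnegative frequencies follow the integrable cubic Szeg\H o equation for times of order at most $\eps^{-2}\log(1/\eps)$. They deduced that $H^s$ norms can be amplified by a power of $\log(1/\eps)$. Pocovnicu points out that one must reach times $\eps^{-2-\beta}$, $\beta>0$, to see the norm itself become large.

On the line, G\'erard, Lenzmann, Pocovnicu and Rapha\"el \cite{GLPR} constructed focusing solutions with large transient growth. Chen \cite{ChL} obtained unbounded orbits on the line by placing wave packets far apart. For smooth data his lower bound is logarithmic and holds along a sequence of times.

On the circle the best result is also due to Chen \cite{ChT}. He constructs defocusing solutions in $\bigcap_{r<3/2}C(\R,H^r)$ whose $H^s$ norms grow exponentially for $1/2<s<3/2$. There is one such solution for each profile in an explicit family, obtained by integrating backwards from $t=+\infty$. Their energies are bounded away from zero. Their limited regularity is not an artifact of the proof: Chen shows that, for almost all values of the parameters, they do not belong to $H^{3/2}$.

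For smooth defocusing solutions on $\T$, Thirouin \cite{Th} proved the upper bound $Ce^{Bt^2}$. To our knowledge, no smooth solution of \eqref{HW} on $\T$ with an unbounded Sobolev norm as $t\to\infty$ was known, for either sign. Smooth unbounded orbits are known for integrable models, such as the Szeg\H o equation \cite{GG17} and its perturbation studied by Xu \cite{Xu}. For the cubic Schr\"odinger equation on $\T^2$, the unbounded orbits of \cite{ChN} are constructed in a fixed space $H^s$.

\subsection*{New results}

\begin{theorem}[Two Fourier modes]\label{thm1}
Let $0<\kappa'<\sqrt2$. For every sufficiently large integer $m$ there is $A_m>0$, with $A_m\to\sqrt2$ as $m\to\infty$, such that the solution of the defocusing equation \eqref{HW} with
\[
u(0,x)=A_me^{-ix}+e^{i(m-1)x}
\]
satisfies
\[
\|u(t)\|_{H^s}\ge c\,e^{(2s-1)\kappa'|t|}\qquad\text{for all } t\in\R,\ s>\tfrac12,
\]
where $c=c(s,m,\kappa')>0$.
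\end{theorem}

Thus no subexponential bound holds in any $H^s$ with $s>1/2$, even for trigonometric polynomial data.

The growth is stable up to the adjustment of one real parameter. We write $\Pi_{\le0}$, $\Pi_{>0}$, and so on, for the projections on the indicated frequencies. For $0<\rho<1$ put
\[
Q_\rho(x)=\frac{(1-\rho^2)e^{ix}}{1-\rho e^{ix}}.
\]

\begin{theorem}[Stability]\label{thm2}
Let $1\le k<m$ be integers. Let $a_*,\beta>0$ satisfy $|a_*-\beta|<\sqrt{2k}<a_*+\beta$, and let
\[
0<\kappa'<\kappa:=\Big(a_*^2\beta^2-\tfrac14(a_*^2+\beta^2-2k)^2\Big)^{1/2}.
\]
There is $\delta_*>0$ with the following property. Let $u_0\in C^\infty(\T)$ have its frequencies in $-k+m\Z$, and suppose that
\[
\big\|u_0-e^{-ikx}\big(\beta+a_*Q_\rho(mx)\big)\big\|_{H^{1/2}}<\delta_*
\quad\text{for some }\rho\in(1-\delta_*,1).
\]
Then there is $\theta\in\R$ such that the defocusing solution with datum $e^{i\theta}\Pi_{\le0}u_0+\Pi_{>0}u_0$ satisfies
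\[
\|u(t)\|_{H^s}\ge \frac{a_*}{3}\,e^{(2s-1)\kappa't}\qquad\text{for all }t\ge0,\ s>\tfrac12 .
\]
\end{theorem}

Since $\beta$ is arbitrary (take $a_*^2=\beta^2+2k$), there are trigonometric polynomial data with exponential growth at every positive mass.

The last theorem concerns the small-data regime of \cite{GG12,Po}.

\begin{theorem}[Small analytic data]\label{thm3}
There are $\rho\in(0,1)$ and $\eps_0,c_0>0$ with the following property. For each sign in \eqref{HW} and each $0<\eps<\eps_0$ there is $\theta\in\R$ such that the solution with
\[
u(0,x)=\eps\Big(\frac{e^{i\theta}}{1-2^{-1/2}e^{-ix}}+\sqrt2\,Q_\rho(x)\Big)
\]
satisfies
\[
\|u(t)\|_{H^s}\ge\frac\eps3\,e^{(s-\frac12)\eps^2t}\qquad\text{for all }s>\tfrac12 .
\]
This holds for all $t\ge0$ in the focusing case, and for $0\le t\le c_0\eps^{-3}$ in the defocusing case.
\end{theorem}

In each case we prove more: a fixed amount of kinetic energy lies at exponentially large frequencies; see \eqref{escape}. We do not prove matching upper bounds. We also leave open whether small \emph{defocusing} solutions can keep growing forever.

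\subsection*{Method}
Our solutions consist of a left-moving wave, a concentrating right-moving bubble, and a remainder. On the circle the remainder cannot disperse, and the only uniform information we have on it is smallness in $H^{1/2}$. Its $L^\infty$ norm is not controlled, and its $L^2$ norm may be exponentially larger than that of the bubble. We therefore do not try to approximate the solution.

Instead we detect the bubble through the top singular vector $f$ of a Hankel operator. The number $\zeta=\hat f(0)$ is small only if the bubble is concentrated. The main point is that, after a rotation, $\zeta$ obeys a hyperbolic linear equation in the plane, with an error that is small \emph{relative to $|\zeta|$}. This uses only $H^{1/2}$ bounds (Proposition \ref{step}). The conservation laws supply these bounds, and a shooting argument in the spirit of Wa\.zewski \cite{Wa} selects an orbit along which $\zeta$ decays exponentially. The argument runs forwards in time, so the regularity of the datum is ours to choose.

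The Hankel operator we use and its Lax pair for the Szeg\H o equation are due to G\'erard and Grellier \cite{GG10,GGtori}. The reduction \eqref{red1}, which links the defocusing equation to Xu's model \cite{Xu}, appears in Chen \cite{ChT}, as do the triangle condition and the rate in Theorem \ref{thm2}. The new ingredients are the relative estimates of Sections \ref{sec:hankel}--\ref{sec:step}, the forward trapping argument, and the small-data mechanism, in which a left-moving Szeg\H o soliton drives the bubble. Apart from well-posedness, the only result we import is an invariance property from \cite{Xu}, stated in the proof of Theorem \ref{thm1}.

\section{Reduction and notation}

Write $z=e^{iy}$, $\langle f,g\rangle=\int f\bar g$, $\|\cdot\|_r=\|\cdot\|_{L^r}$, $\Pi=\Pi_{\ge0}$, $\Pi_-=\Pi_{<0}$ and $L^2_+=\Pi L^2$. We study
\begin{equation}\label{model}
i\partial_tv=Lv+|v|^2v,\qquad
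Lz^n=\begin{cases}0,&n\ge1,\\(\alpha+\Lambda|n|)z^n,&n\le0,\end{cases}
\end{equation}
where $\alpha\ge0$ and $\Lambda$ is real with $|\Lambda|\ge1$. For $1\le k<m$, the substitution
\begin{equation}\label{red1}
u(t,x)=e^{-ik(x-t)}v(t,m(x-t))
\end{equation}
turns the defocusing equation into \eqref{model} with $\alpha=2k$ and $\Lambda=2m$. The substitutions
\begin{equation}\label{red2}
u(t,x)=\eps\,v(\eps^2t,x-t),\qquad u(t,x)=\eps\,\ol{v(\eps^2t,t-x)}
\end{equation}
turn the defocusing and the focusing equation, respectively, into \eqref{model} with $\alpha=0$. In the first case $\Lambda=2\eps^{-2}$, and in the second $\Lambda=-2\eps^{-2}$. We have $\|u\|_{H^s}\ge\|v\|_{H^s}$ in \eqref{red1} and $\|u\|_{H^s}=\eps\|v\|_{H^s}$ in \eqref{red2}. All solutions below are smooth and global.

We decompose $v$ as follows:
\[
h=\Pi_-v,\qquad c=\hat v(0),\qquad v_+=\Pi_{>0}v,\qquad w=c+v_+,\qquad U=h+c .
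\]
Let $P_\pm=\sum_{n>0}n|\hat v(\pm n)|^2$. Conservation of mass, momentum and the energy $\langle Lv,v\rangle+\frac12\|v\|_4^4$ shows that
\begin{equation}\label{cons}
M=\|v\|_2^2,\qquad P_+-P_-,\qquad \Lambda P_+-\alpha\|v_+\|_2^2+\tfrac12\|v\|_4^4
\end{equation}
are constant in time. The left-moving part solves a transport equation:
\begin{equation}\label{transport}
(\partial_t-\Lambda\partial_y)U=-i\alpha U-i\Pi_{\le0}(|v|^2v).
\end{equation}
Applying $\Pi_-$ gives the corresponding equation for $h$. We exploit these equations through the identity
\begin{equation}\label{ibp}
i\Lambda n\int_{t'}^{t''}\hat\phi(t,n)\,dt=\hat\phi(t'',n)-\hat\phi(t',n)-\int_{t'}^{t''}\hat\psi(t,n)\,dt,
\qquad \psi=(\partial_t-\Lambda\partial_y)\phi .
\end{equation}

For $2\le r<\infty$ let $\|\phi\|_{(r)}=\|\hat\phi\|_{\ell^{r'}}$, where $1/r+1/r'=1$. Fourier projections and conjugation do not increase these norms. By Young's inequality, $\|\phi\psi\|_{(r)}\le\|\phi\|_{(r_1)}\|\psi\|_{(r_2)}$ if $1/r=1/r_1+1/r_2$. Moreover,
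\begin{equation}\label{sob}
\|\phi\|_r\le\|\phi\|_{(r)}\le\sqrt r\,\|\phi\|_{H^{1/2}} .
\end{equation}
The first inequality is Hausdorff--Young. The second follows from H\"older's inequality and the bound $\sum_n(1+|n|)^{-r/(r-2)}\le r-1$ for $r>2$. By interpolation, a family that is bounded in $H^{1/2}$ and tends to zero in $L^2$ tends to zero in every $L^r$ with $r<\infty$.

\section{Hankel operators close to rank one}\label{sec:hankel}

Define an antilinear operator on $L^2_+$ by
\[
K\phi=K_v\phi=\Pi(\bar zv\bar\phi),\qquad\text{that is,}\qquad
\widehat{K\phi}(j)=\sum_{l\ge0}\hat v(j+l+1)\ol{\hat\phi(l)} .
\]
It depends only on $v_+$, and its squared Hilbert--Schmidt norm is $P_+$. If $S$ denotes multiplication by $z$, then for $\phi,\psi\in L^2_+$,
\begin{equation}\label{Kid}
\langle K\phi,\psi\rangle=\langle K\psi,\phi\rangle,\qquad KS=S^*K,\qquad K1=S^*w=\bar zv_+,\qquad
\Pi_-(\bar w\phi)=\bar z\,\ol{K\phi}.
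\end{equation}
The operator $K$ is compact and self-adjoint for the real inner product $\Re\langle\cdot,\cdot\rangle$, and it anticommutes with $i$. Its eigenvalues are therefore $\pm a_j$, where $a_1\ge a_2\ge\dots$ are its singular values. Set
\[
a=a_1=\|K\|,\qquad d^2=P_+-a^2=\sum_{j\ge2}a_j^2 .
\]
Suppose $d<a$. Then $a$ is a simple eigenvalue, so there is $f$, unique up to sign, with
\[
Kf=af,\qquad\|f\|_2=1 .
\]
The complex orthogonal complement $f^\perp$ is invariant under $K$, and $K$ has norm at most $d$ on it. The quantities $a$, $d$ and $\pm f$ depend continuously on $v\in H^{1/2}$. Put
\[
\zeta=\hat f(0),\qquad p=\langle f,zf\rangle,\qquad g=\Pi(\bar wf)=\bar wf-a\bar z\bar f .
\]
The last equality comes from \eqref{Kid}.

The next lemma bounds the low frequencies of $f$ and $g$ by a multiple of $|\zeta|$, however small $|\zeta|$ is compared with $d$.

\begin{lemma}\label{hankel}
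Let $v$ be smooth, with $\|v\|_{H^{1/2}}\le R$, $a>0$ and $d\le\mu a$, where $0\le\mu\le\frac1{16}$. Then $\zeta\ne0$, and:
\begin{enumerate}
\item[(a)] $\|\Pi_{<n}f\|_2\le2|\zeta|n^{\frac12+2\mu}$ and $\|\Pi_{<n}g\|_2\le C_R|\zeta|n^{11/16}$ for all integers $n\ge1$;
\item[(b)] $1-|p|^2\le2|\zeta|^2$ and $\|(1-pz)f-\zeta\|_2\le2\mu|\zeta|$;
\item[(c)] $\|v_+\|_2^2\le a^2|\zeta|^2+d^2$;
\item[(d)] $\sum_{j>\mathcal N}j|\hat v(j)|^2\ge a^2/4$, where $\mathcal N=(4|\zeta|)^{-2/(1+4\mu)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathsf f_n=\|\Pi_{<n}f\|_2$ and $p_n=\langle f,z^nf\rangle$. Write $z^nf=\bar p_nf+e_n$, where $e_n\perp f$ and $\|e_n\|_2^2=1-|p_n|^2$. Applying $a^{-1}K$ gives
\begin{equation}\label{shift}
S^{*n}f=p_nf+\psi_n,\qquad\psi_n\perp f,\qquad\|\psi_n\|_2^2\le\mu^2(1-|p_n|^2).
\end{equation}
Hence
\[
\mathsf f_n^2=1-\|S^{*n}f\|_2^2\ge(1-\mu^2)(1-|p_n|^2),\qquad\text{and so}\qquad\|\psi_n\|_2\le2\mu\,\mathsf f_n .
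\]
For $n=1$ this proves (b), because $\mathsf f_1=|\zeta|$ and $(1-pz)f-\zeta=z\psi_1$.

Next,
\[
\mathsf f_{2n}^2=\mathsf f_n^2+\|\Pi_{<n}S^{*n}f\|_2^2\le\big(1+(1+2\mu)^2\big)\mathsf f_n^2\le2^{1+4\mu}\,\mathsf f_n^2 .
\]
Iteration gives the first bound in (a). In particular $\zeta\ne0$.

Let $\mathsf g_n=\|\Pi_{<n}g\|_2$. Since $\langle f,K1\rangle=a\bar\zeta$,
\[
\hat g(0)=\langle f,w\rangle=\bar c\zeta+\langle S^*f,K1\rangle=\bar c\zeta+ap\bar\zeta+\langle\psi_1,K1\rangle .
\]
Thus $\mathsf g_1\le C_R|\zeta|$. By \eqref{shift},
\[
S^{*n}g=\Pi(\bar wS^{*n}f)=p_ng+\Pi(\bar w\psi_n).
\]
The H\"older and Hausdorff--Young inequalities give
\[
\|\Pi_{<n}\Pi(\bar w\psi_n)\|_2\le n^{1/16}\|\bar w\psi_n\|_{16/9}\le n^{1/16}\|w\|_{16}\|\psi_n\|_2\le C_R|\zeta|n^{11/16}.
\]
Therefore $\mathsf g_{2n}\le\sqrt2\,\mathsf g_n+C_R|\zeta|n^{11/16}$. Since $\sqrt2<2^{11/16}$, iteration completes the proof of (a).

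For (c), write $1=\bar\zeta f+e$ with $e\perp f$ and $\|e\|_2\le1$. Then $\bar zv_+=K1=a\zeta f+Ke$, and the sum is orthogonal.

For (d), let $n=\lfloor\mathcal N\rfloor$. By (a), $\|\Pi_{<n}f\|_2\le\frac12$. Hence $a=\|Kf\|_2\le\frac a2+\|K\Pi_{\ge n}\|$. The squared Hilbert--Schmidt norm of $K\Pi_{\ge n}$ is $\sum_{j>n}(j-n)|\hat v(j)|^2$, which gives (d).
\end{proof}

\section{An almost holomorphic linear system}\label{sec:lax}

In this section $v$ solves \eqref{model}, with $\alpha\le R$ and $\|v(t)\|_{H^{1/2}}\le R$ on $[0,T]$, where $T\le1$. We assume that $v(0)$ satisfies the hypotheses of Lemma \ref{hankel}. The symbols $a,f,g,\zeta$ refer to time $0$. Constants depend only on $R$. Put
\[
\nu=\sup_{[0,T]}\|h(t)\|_{H^{1/2}},\qquad\eta=\min\big(\nu^{1/8},|\Lambda|^{-1}\big).
\]

For each $y$, define $F(t,y)$ by the ordinary differential equation
\begin{equation}\label{Feq}
i\partial_tF=\big(|v|^2+\tfrac{a^2}2\big)F-a\bar zv\bar F,\qquad F(0)=f .
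\end{equation}
We will show that $F(t)$ is very nearly a singular vector of $K_{v(t)}$.

Let $F^\sharp=a\bar z\bar F$ and $G=\bar wF-F^\sharp$, so that $G(0)=g$. Let $\mathfrak n=\Pi_-(|v|^2v)-\alpha c$. Equations \eqref{model} and \eqref{Feq} give
\[
i\partial_t\bar w=\bar{\mathfrak n}-|v|^2\bar v,\qquad
i\partial_tF^\sharp=-\big(|v|^2+\tfrac{a^2}2\big)F^\sharp+a^2\bar vF .
\]
Consequently
\[
i\partial_tG=\big(\bar{\mathfrak n}-|v|^2\bar h+\tfrac{a^2}2\bar w-a^2\bar v\big)F+\big(\tfrac{a^2}2+v\bar h\big)F^\sharp .
\]
Substituting $F^\sharp=\bar wF-G$ here and in \eqref{Feq}, we obtain the complex-linear system
\begin{equation}\label{system}
i\partial_t\binom FG=\cM\binom FG,\qquad
\cM=\begin{pmatrix}\frac{a^2}2+v\bar h&v\\[2pt] \bar{\mathfrak n}-a^2\bar h-v\bar h^2&-\frac{a^2}2-v\bar h\end{pmatrix}.
\end{equation}
The functions $w$, $\bar h$ and $\bar{\mathfrak n}$ have only nonnegative frequencies, and $v=w+h$. Hence
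\begin{equation}\label{neg}
\Pi_-\cM=\Pi_-\cB,\qquad\cB=\begin{pmatrix}|h|^2&h\\-|h|^2\bar h&-|h|^2\end{pmatrix}.
\end{equation}
This is the key structural fact. The negative frequencies of $\cM$ involve only the left-moving wave $h$, so they gain a derivative when integrated in time.

Let $\Phi(t,y)$ be the fundamental matrix of \eqref{system}, with $\Phi(0,y)=I$.

\begin{lemma}\label{dyson}
There is $\tau=\tau(R)\in(0,1]$ such that, for $0\le t\le\min(T,\tau)$ and $N\ge1$,
\[
\|\Pi_{\le-N}\Phi(t)\|_{(16)}\le C\min\Big(\nu,\frac1{|\Lambda|N}\Big)\le C\eta N^{-7/8}.
\]
\end{lemma}

\begin{proof}
By \eqref{sob}, for all $r\ge2$ and $i,j\in\{1,2\}$,
\begin{equation}\label{graded}
\|\cM_{ij}(t)\|_{(r)}\le Cr^{1+(i-j)/2}.
\end{equation}
Likewise $\|\cB\|_{(r)}\le C\nu r^{3/2}$. The transport equation for $h$ and the Leibniz rule give $\|(\partial_t-\Lambda\partial_y)\cB\|_{(r)}\le Cr^{5/2}$. By \eqref{neg} and \eqref{ibp}, for any $N'>0$ and $t',t''\in[0,T]$,
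\begin{equation}\label{gain}
\Big\|\int_{t'}^{t''}\Pi_{\le-N'}\cM\,dt\Big\|_{(r)}\le Cr^{5/2}\min\Big(\nu,\frac1{|\Lambda|N'}\Big).
\end{equation}

Expand $\Phi=I+\sum_{\ell\ge1}(-i)^\ell\Phi^{(\ell)}$, where
\[
\Phi^{(\ell)}(t)=\int_{0<t_\ell<\dots<t_1<t}\cM(t_1)\cdots\cM(t_\ell)\,dt_1\cdots dt_\ell .
\]
Fix $\ell$ and split $\cM=\cM'+\cM''$ with $\cM''=\Pi_{\le-N/\ell}\cM$. The integrand equals
\[
\cM'(t_1)\cdots\cM'(t_\ell)+\sum_{j=1}^\ell\cM'(t_1)\cdots\cM'(t_{j-1})\,\cM''(t_j)\,\cM(t_{j+1})\cdots\cM(t_\ell).
\]
The first product has only frequencies $>-N$, so it does not contribute.

In the $j$th term of the sum, integrate first in $t_j$ and use \eqref{gain}. The other variables range over a simplex of volume at most $\tau^{\ell-1}/(\ell-1)!$. Estimate all $\ell$ factors in $\|\cdot\|_{(r)}$ with $r=16\ell$. The exponents in \eqref{graded} telescope in a matrix product, so a block of $n$ consecutive factors contributes at most $C^nr^{n+1/2}$. There are two blocks, of total length $\ell-1$. Therefore
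\begin{align*}
\|\Pi_{\le-N}\Phi^{(\ell)}(t)\|_{(16)}
&\le\ell\,\frac{\tau^{\ell-1}}{(\ell-1)!}\,C^\ell(16\ell)^{\ell+5/2}\min\Big(\nu,\frac\ell{|\Lambda|N}\Big)\\
&\le C_0^\ell\,\tau^{\ell-1}\min\Big(\nu,\frac1{|\Lambda|N}\Big),
\end{align*}
with $C_0=C_0(R)\ge1$. Take $\tau=1/(2C_0)$ and sum over $\ell$. The last inequality of the lemma follows from $|\Lambda|\ge1$ and $N\ge1$.
\end{proof}

\begin{lemma}\label{approx}
For $0\le t\le\min(T,\tau)$,
\[
\|\Pi_-F(t)\|_2+\|(K_{v(t)}-a)\Pi F(t)\|_2+\big|\|F(t)\|_2-1\big|\le C\eta|\zeta| .
\]
\end{lemma}

\begin{proof}
Let $Y=(F,G)^{\mathsf T}$. Then $Y(t)=\Phi(t)Y(0)$, and $Y(0)=(f,g)^{\mathsf T}$ has only nonnegative frequencies. For $N=1,2,4,\dots$ let $\Phi_N$ be the part of $\Phi(t)$ with frequencies in $(-2N,-N]$. Then
\[
\Pi_-Y(t)=\sum_N\Pi_-\big(\Phi_N\,\Pi_{<2N}Y(0)\big).
\]
The $N$th term has at most $2N$ frequencies, so its $L^{16/7}$ norm is at most $(2N)^{1/16}$ times its $L^2$ norm. Also $\|\Phi_N\|_\infty\le CN^{1/16}\|\Phi_N\|_{(16)}$. Lemmas \ref{hankel}(a) and \ref{dyson} now give
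\begin{equation}\label{Yneg}
\|\Pi_-Y(t)\|_{16/7}\le C\eta|\zeta|\sum_NN^{\frac1{16}+\frac1{16}-\frac78+\frac{11}{16}}\le C\eta|\zeta| .
\end{equation}

By the definition of $G$ and the last identity in \eqref{Kid},
\[
\bar z\,\ol{(K_{v(t)}-a)\Pi F}=\Pi_-G-\bar w\,\Pi_-F .
\]
Since $\|w\|_{16}\le C$, the right side is $O(\eta|\zeta|)$ in $L^2$.

Finally, \eqref{Feq} gives $\frac d{dt}\|F\|_2^2=-2a\Im\int\bar zv\bar F^2$. By \eqref{Yneg}, replacing $F$ by $\Pi F$ in this integral costs $O(\eta|\zeta|\|F\|_2)$. After the replacement the integral is
\[
\langle K_{v(t)}\Pi F,\Pi F\rangle=a\|\Pi F\|_2^2+O(\eta|\zeta|\|F\|_2),
\]
and its main term is real. Hence $\big|\frac d{dt}\|F\|_2\big|\le C\eta|\zeta|$.
\end{proof}

\section{A hyperbolic equation for the bubble}\label{sec:step}

We work near a left-moving profile $b$, in one of two regimes.

\smallskip
\noindent\textbf{Regime I.} Here $k,a_*,\beta$ are as in Theorem \ref{thm2}, $\alpha=2k$, $\Lambda\ge2k+2$, and $b$ is the constant $\beta$.

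\noindent\textbf{Regime II.} Here $\alpha=0$, $|\Lambda|$ is large, $a_*=\sqrt2$, $\beta=1$, and $b=(1-2^{-1/2}\bar z)^{-1}$.
\smallskip

From now on all constants are independent of $\Lambda$. In both regimes $\hat b(0)=\beta$. Define
\[
M_*=\|b\|_2^2,\qquad\omega=\alpha+\frac1\beta\int|b|^2b,\qquad\gamma=M_*+\frac{a_*^2-\omega}2 .
\]
In Regime I, $\gamma=\frac12(a_*^2+\beta^2-2k)$. In Regime II,
\[
M_*=P_-(b)=2,\qquad\|b\|_4^4=12,\qquad\omega=4,\qquad\gamma=1 .
\]
In both regimes $|\gamma|<a_*\beta$. Hence the real-linear equation
\begin{equation}\label{saddle}
i\dot\xi=\gamma\xi+a_*\beta\,\bar\xi
\end{equation}
is a saddle, with eigenvalues $\pm\kappa$, where $\kappa=(a_*^2\beta^2-\gamma^2)^{1/2}$. In Regime II, $\kappa=1$. We denote the flow of \eqref{saddle} by $e^{t\mathcal A}$.

Let $\cO=\{e^{i\theta}b(\cdot-y_0):\theta,y_0\in\R\}$. For small $\delta>0$, let $\cT_\delta$ be the set of smooth $v$ such that
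\[
d<\delta,\qquad|a-a_*|<\delta,\qquad|\zeta|<\delta,\qquad\dist_{H^{1/2}}(U,\cO)<\delta .
\]
This set is open among smooth functions for the $H^{1/2}$ topology. It is bounded in $H^{1/2}$ by a fixed $R\ge\alpha$, and we take $\tau=\tau(R)$ from Lemma \ref{dyson}.

On $\cT_\delta$, Lemma \ref{hankel} applies with $\mu=2\delta/a_*$, and $\zeta$, $p$, $c$ do not vanish. Put $q=p/|p|$ and define $\xi$, up to sign, by
\begin{equation}\label{xi}
\xi^2=\zeta^2\,\bar q\,\frac{\bar c}{|c|}.
\end{equation}
The right side is continuous and nonzero on $\cT_\delta$, and $|\xi|=|\zeta|$. Along paths we always choose $f$ and $\xi$ continuously. Lemma \ref{hankel}(b) gives
\begin{equation}\label{qf}
\|(1-qz)f-\zeta\|_2\le C\delta|\zeta| .
\end{equation}

\begin{proposition}\label{step}
Let $\delta$ be small, and in Regime II assume $|\Lambda|\ge1/\delta$. Let $v$ be a solution of \eqref{model} that stays in $\cT_\delta$ on $[0,T]$, where $T\le\tau$. Then, for $0\le t\le T$,
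\[
|a(t)-a(0)|\le\frac C{|\Lambda|}|\xi(0)|,\qquad|\xi(t)-e^{t\mathcal A}\xi(0)|\le o(1)\,|\xi(0)| .
\]
Here $o(1)\to0$ as $\delta\to0$, uniformly in $v$, $t$ and $\Lambda$.
\end{proposition}

\begin{proof}
The symbols $a,f,\zeta,q$ without an argument refer to time $0$. In Regime I we have $\nu\le\delta$, and in Regime II we have $|\Lambda|^{-1}\le\delta$. So $\eta=o(1)$ in both.

\emph{Step 1: the singular vector.} Apart from the simple eigenvalue $a(t)$, the spectrum of $K_{v(t)}$ is at distance at least $a_*/2$ from $a$. Let $\chi(t)=\Re\langle\Pi F(t),f(t)\rangle$. Lemma \ref{approx} and the spectral theorem give
\[
\|\Pi F(t)-\chi(t)f(t)\|_2+|\chi(t)|\,|a(t)-a|\le C\eta|\zeta| .
\]
Lemma \ref{approx} then also gives $|\chi(t)|=1+O(\eta|\zeta|)$. Since $\chi(0)=1$, continuity forces $\chi>0$. Therefore
\begin{equation}\label{Ff}
\|F(t)-f(t)\|_2+|a(t)-a|\le C\eta|\zeta| .
\end{equation}
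This proves the first assertion, because $\eta\le|\Lambda|^{-1}$.

\emph{Step 2: time averages of $v$.} By Lemma \ref{hankel}(c), $\|v_+(t)\|_2\le C\delta$. So at each time $v$ is within $o(1)$ of a point of $\cO$ in every $L^r$, $r<\infty$. It follows that
\[
i\dot c=\alpha c+\int|v|^2v=\omega c+o(1),\qquad|c|=\beta+o(1).
\]
Hence $c(t)=c_*(t)+o(1)$, where $c_*(t)=\beta e^{-i\omega t}c(0)/|c(0)|$. We claim that
\begin{equation}\label{avg}
\Big\|\int_0^t(v-c_*)\,dt'\Big\|_8+\Big\|\int_0^t(|v|^2-M_*)\,dt'\Big\|_8=o(1).
\end{equation}
In Regime I the integrands are already $o(1)$ in $L^8$. In Regime II we may replace $v$ by $U$. The spatial means of $U-c_*$ and $|U|^2-M_*$ are $o(1)$. By \eqref{transport}, the functions $U$ and $|U|^2$ and their images under $\partial_t-\Lambda\partial_y$ are bounded in $\|\cdot\|_{(8)}$. By \eqref{ibp}, the nonzero modes therefore contribute $O(1/|\Lambda|)$. This proves \eqref{avg}.

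\emph{Step 3: removing the singularity.} Let $Z=(1-qz)F$. Since $(1-qz)\bar z=-q\,\ol{(1-qz)}$, equation \eqref{Feq} becomes
\[
i\partial_tZ=\big(|v|^2+\tfrac{a^2}2\big)Z+aqv\bar Z .
\]
By \eqref{qf}, $\|Z(0)-\zeta\|_2=o(1)|\zeta|$. Pointwise, $|Z(t)|\le|Z(0)|\exp(a\int_0^t|v|\,dt')$. The exponential is bounded in $L^4$, as one sees by expanding it in series and using \eqref{sob}. Thus $\|Z(t)\|_{4/3}\le C|\zeta|$.

Let $Z_*(t)\in\mathbb C$ solve
\[
i\dot Z_*=\big(M_*+\tfrac{a_*^2}2\big)Z_*+a_*qc_*\bar Z_*,\qquad Z_*(0)=\zeta .
\]
Write the two equations as $\partial_tZ=\mathsf A(t,y)Z$ and $\dot Z_*=\mathsf A_*(t)Z_*$, with real $2\times2$ matrices. Let $\mathsf W=\int_0^t(\mathsf A-\mathsf A_*)\,dt'$. Then $\|\mathsf A\|_8+|\mathsf A_*|\le C$, and $\|\mathsf W\|_8=o(1)$ by \eqref{avg}. The function $E=Z-\mathsf WZ-Z_*$ satisfies
\[
\partial_tE=\mathsf A_*E+(\mathsf A_*\mathsf W-\mathsf W\mathsf A)Z .
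\]
The source term, $E(0)$ and $\mathsf WZ$ are all $o(1)|\zeta|$ in $L^1$. Gronwall's lemma and \eqref{Ff} yield
\begin{equation}\label{L1}
\|(1-qz)f(t)-Z_*(t)\|_1=o(1)|\zeta| .
\end{equation}

\emph{Step 4: conclusion.} The zeroth Fourier coefficient in \eqref{L1} gives $\zeta(t)=Z_*(t)+o(1)|\zeta|$. In particular $|\zeta(t)|$ is comparable to $|\zeta|$. The first Fourier coefficient gives $\hat f(t,1)=q\zeta(t)+o(1)|\zeta|$. On the other hand, \eqref{qf} at time $t$ gives $\hat f(t,1)=q(t)\zeta(t)+o(1)|\zeta|$. Hence $q(t)=q+o(1)$.

With the appropriate continuous square root, it follows that
\[
\xi(t)=\xi_*(t)+o(1)|\zeta|,\qquad\xi_*(t):=\big(qc_*(t)/\beta\big)^{-1/2}Z_*(t),\qquad\xi_*(0)=\xi(0).
\]
Since $i\dot c_*=\omega c_*$, the function $\xi_*$ solves \eqref{saddle}.
\end{proof}

\section{Trapping and shooting}

Call a datum \emph{$\delta_1$-prepared} if it belongs to $\cT_{\delta_1}$ and if, in Regime II, we also have $|\Lambda|\ge1/\delta_1$ and $|\Lambda|d^2<\delta_1$. Define the time horizon
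\[
T_*=\begin{cases}\delta_1\Lambda^{1/2}&\text{in Regime II with }\Lambda>0,\\ \infty&\text{otherwise.}\end{cases}
\]
The next lemma shows that $a$ can serve as an additional conservation law.

\begin{lemma}\label{trap}
Fix a small $\delta>0$ and a constant $C_1$. The following holds for all sufficiently small $\delta_1$. Suppose that $v(0)$ is $\delta_1$-prepared, that $v(t)\in\cT_\delta$ on a finite interval $[0,T]$ with $T\le T_*$, and that
\begin{equation}\label{hyp}
|\zeta(t)|+\int_0^t|\zeta|\,dt'+|\Lambda|\,|a(t)-a(0)|\le C_1\delta_1\qquad\text{on }[0,T].
\end{equation}
Then $v(t)\in\cT_{\delta/2}$ on $[0,T]$.
\end{lemma}

\begin{proof}
In this proof $o(1)$ refers to $\delta_1\to0$. We must show that $d(t)$ and $\dist_{H^{1/2}}(U(t),\cO)$ are $o(1)$. At time $0$,
\[
M=M_*+o(1),\qquad P_-(0)=P_-(b)+o(1),\qquad\|v(0)\|_4=\|b\|_4+o(1).
\]

\emph{Regime I.} We have $\|v(t)\|_4^4\ge M^2$ and $\|v(0)\|_4^4=M^2+o(1)$. The third quantity in \eqref{cons} and Lemma \ref{hankel}(c) give
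\[
\Lambda\big(a(t)^2+d(t)^2\big)-\alpha\big(a(t)^2|\zeta(t)|^2+d(t)^2\big)\le\Lambda\big(a(0)^2+d(0)^2\big)+o(1).
\]
Divide by $\Lambda$. Since $1-\alpha/\Lambda\ge1/(k+1)$, we get $d(t)=o(1)$. Hence $P_+(t)=P_+(0)+o(1)$, and conservation of momentum gives $P_-(t)=o(1)$. Finally,
\[
|c(t)|^2=M-\|v_+(t)\|_2^2-\|h(t)\|_2^2=\beta^2+o(1).
\]

\emph{Regime II.} Since $\|v\|_4$ is bounded on $\cT_\delta$, \eqref{cons} gives $P_\pm(t)=P_\pm(0)+O(1/|\Lambda|)$. Together with \eqref{hyp} and Lemma \ref{hankel}(c), this yields
\begin{equation}\label{dsmall}
d(t)^2\le C/|\Lambda|,\qquad\|v_+(t)\|_2\le C\big(|\zeta(t)|+|\Lambda|^{-1/2}\big)=o(1).
\end{equation}
Thus $\|U(t)\|_2^2=2+o(1)$ and $P_-(t)=2+o(1)$. We claim that
\begin{equation}\label{L4}
\|U(t)\|_4^4\ge12-o(1).
\end{equation}
If $\Lambda<0$, this follows from \eqref{cons}, which gives
\[
\tfrac12\|v(t)\|_4^4-\tfrac12\|v(0)\|_4^4=|\Lambda|\big(P_+(t)-P_+(0)\big)\ge|\Lambda|\big(a(t)^2-a(0)^2-d(0)^2\big)\ge-o(1).
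\]
If $\Lambda>0$, we use \eqref{transport}:
\[
\tfrac14\tfrac d{dt}\|U\|_4^4=\Im\big\langle|v|^2v-|U|^2U,\ \Pi_{\le0}(|U|^2U)\big\rangle .
\]
The first entry is $O(\|v_+\|_2)$ in $L^{4/3}$, and the second is bounded in $L^4$. By \eqref{dsmall}, \eqref{hyp} and $T\le\delta_1\Lambda^{1/2}$, the time integral is $o(1)$. This proves \eqref{L4}.

It remains to use the variational characterization of $b$ from \cite{GG10}, whose proof we recall. For $V=\sum_{n\ge0}V_n\bar z^n$, the Cauchy--Schwarz inequality gives
\[
\|V\|_4^4=\sum_n\Big|\sum_{j=0}^nV_jV_{n-j}\Big|^2\le\sum_n(n+1)\sum_{j=0}^n|V_jV_{n-j}|^2=\|V\|_2^4+2\|V\|_2^2P_-(V).
\]
Equality forces $V_jV_{n-j}$ to be independent of $j$. If $V\ne0$, this means that $V_0\ne0$ and that $(V_n)$ is a geometric sequence.

Take any sequence of functions $U(t)$ as above, with $\delta_1\to0$. A subsequence converges to some $V$ weakly in $H^{1/2}$ and strongly in $L^4$. Then $\|V\|_2^2=2$, $P_-(V)\le2$ and $\|V\|_4^4\ge12$. So equality holds above and $P_-(V)=2$. Hence the convergence is strong in $H^{1/2}$. The values of $\|V\|_2$ and $P_-(V)$ force $|V_0|=1$ and $|V_1/V_0|^2=\frac12$, that is, $V\in\cO$. This proves $\dist_{H^{1/2}}(U(t),\cO)=o(1)$.
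\end{proof}

Choose eigenvectors $e_\pm$ of $\mathcal A$ for the eigenvalues $\pm\kappa$, of arbitrary lengths. Write $\xi=\xi^+e_++\xi^-e_-$ with $\xi^\pm\in\R$, and set
\[
|\xi|_*=\max(|\xi^+|,|\xi^-|),\qquad\cC=\{\xi:\xi^+>|\xi^-|\}.
\]

\begin{proposition}\label{shoot}
Fix $e_\pm$ and $0<\kappa'<\kappa$. There is $\delta_1>0$, independent of $\Lambda$, with the following property. Consider an $H^1$-continuous path of $\delta_1$-prepared data along which $\xi$ goes from $\cC$ to $-\cC$. Then the solution from some datum on this path satisfies
\begin{equation}\label{escape}
\sum_{j>e^{2\kappa't}}j|\hat v(t,j)|^2\ge\frac{a_*^2}9\qquad\text{for all real }t\text{ with }0\le t\le T_* .
\end{equation}
In particular, $\|v(t)\|_{H^s}\ge\frac{a_*}3e^{(2s-1)\kappa't}$ for these $t$ and all $s>\frac12$.
\end{proposition}

\begin{proof}
Fix $\kappa_1\in(\kappa',\kappa)$. By Proposition \ref{step} we can fix $\delta$ so small that every solution staying in $\cT_\delta$ on $[t,t+\tau]$ satisfies
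\begin{gather}
\xi(t)\in\pm\cC\ \Longrightarrow\ \xi(t+\tau)\in\pm\cC,\label{cone}\\
|\xi^-(t+\tau)|\le e^{-\kappa_1\tau}|\xi(t)|_* .\label{contract}
\end{gather}
We also require $\delta<a_*/3$ and $\kappa_1/(1+4\mu)\ge\kappa'$, where $\mu=2\delta/a_*$. The number $\delta_1<\delta$ is chosen below.

Let $I_\pm$ be the set of parameters of the path with the following property: for some integer $n\ge0$, the solution stays in $\cT_\delta$ on $[0,n\tau]$ and $\xi(n\tau)\in\pm\cC$. Here $\xi$ is continued first along the path and then in time. The sets $I_\pm$ are open by continuous dependence, and they are disjoint by \eqref{cone}. Each contains an endpoint of the path. By connectedness, some parameter belongs to neither. Let $v$ be the corresponding solution.

Suppose that $v$ stays in $\cT_\delta$ on $[0,T]$, where $T\le T_*$. Whenever $n\tau\le T$ we have $\xi(n\tau)\notin\cC\cup(-\cC)$, that is, $|\xi(n\tau)|_*=|\xi^-(n\tau)|$. So \eqref{contract} gives $|\xi(n\tau)|_*\le e^{-\kappa_1n\tau}|\xi(0)|_*$. Apply Proposition \ref{step} on each time step and sum the increments of $a$. This gives
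\begin{equation}\label{decay}
|\zeta(t)|\le C\delta_1e^{-\kappa_1t},\qquad|\Lambda|\,|a(t)-a(0)|\le C\delta_1\qquad\text{on }[0,T],
\end{equation}
where $C$ is independent of $T$, $\delta_1$ and $\Lambda$. Thus \eqref{hyp} holds with a fixed $C_1$. If $\delta_1$ is small enough, Lemma \ref{trap} shows that $v$ stays in $\cT_{\delta/2}$ on $[0,T]$.

By continuity, $v$ stays in $\cT_\delta$ and satisfies \eqref{decay} up to time $T_*$. We may assume $C\delta_1\le\frac14$. Then the number $\mathcal N$ of Lemma \ref{hankel}(d) is at least $e^{2\kappa't}$, and $a(t)\ge\frac23a_*$. This proves \eqref{escape}.
\end{proof}

\section{Proofs of the theorems}

Let $v=U+v_+$ be $\delta_1$-prepared. Then $v^\theta=e^{i\theta}U+v_+$ is $\delta_1$-prepared for every $\theta$. The Hankel operator does not depend on $\theta$, so \eqref{xi} gives $\xi(v^\theta)=e^{-i\theta/2}\xi(v)$. Choose $\theta_0$ with $\xi(v^{\theta_0})\in\cC$. Then $\xi(v^{\theta_0+2\pi})\in-\cC$. By Proposition \ref{shoot},
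\begin{equation}\label{phase}
\text{for some $\theta$, the solution with datum $v^\theta$ satisfies \eqref{escape}.}
\end{equation}
Note also that if $v_+=a_*Q_\rho$, then $K_v$ has rank one, and
\begin{equation}\label{rankone}
a=a_*,\qquad d=0,\qquad f=\frac{\sqrt{1-\rho^2}}{1-\rho z},\qquad|\zeta|=\sqrt{1-\rho^2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Use \eqref{red1} and Regime I. The datum $v$ corresponding to $u_0$ is within $\delta_*$ of $\beta+a_*Q_\rho$ in $H^{1/2}$. So $K_v$ is within $\delta_*$, in Hilbert--Schmidt norm, of the rank-one operator in \eqref{rankone}. It follows that
\[
|a-a_*|\le\delta_*,\qquad d\le\delta_*,\qquad|\zeta|\le\sqrt{1-\rho^2}+C\delta_* .
\]
Hence $v$ is $\delta_1$-prepared if $\delta_*$ is small, and \eqref{phase} proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Use \eqref{red2} and Regime II, with $\kappa'=\frac12$. Fix $\rho$ with $\sqrt{1-\rho^2}<\delta_1$. By \eqref{rankone}, $b+\sqrt2Q_\rho$ is $\delta_1$-prepared as soon as $2\eps^{-2}\ge1/\delta_1$. Now apply \eqref{phase}.

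In the focusing case $\Lambda<0$, so $T_*=\infty$. The conjugation in \eqref{red2} only changes $\theta$ into $-\theta$ in the datum. In the defocusing case $T_*=\sqrt2\,\delta_1/\eps$, which corresponds to the time $\sqrt2\,\delta_1\eps^{-3}$ for $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Use \eqref{red1} with $k=1$. The datum becomes $v(0)=A+z$. We work in Regime I with $a_*=1$ and $\beta=\sqrt3$, so that $\gamma=1$ and $\kappa=\sqrt2$. We will show that the flow carries a segment of such data to a path as in Proposition \ref{shoot}.

\emph{Step 1: the cones.} For $\sigma\in[-1,1]$ let
\[
\phi(\sigma)=\frac12\arccos\frac{\sigma-2}{2\sqrt3}\in\Big(0,\frac\pi2\Big).
\]
In terms of $\phi=\arg\xi$, equation \eqref{saddle} reads
\[
\dot\phi=-(1+\sqrt3\cos2\phi),\qquad\tfrac d{dt}\log|\xi|=-\sqrt3\sin2\phi .
\]
So we may take $e_-=e^{i\phi(0)}$. The points $e^{i\phi(\pm1)}$ lie on opposite sides of the line $\R e_-$. Choose $e_+$ so short that one of them lies in $\cC$ and the other in $-\cC$. Proposition \ref{shoot} now provides $\delta_1$, independent of $m$.

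\emph{Step 2: the limit equation.} Let $W$ solve
\begin{equation}\label{xu}
i\partial_tW=2\hat W(0)+\Pi(|W|^2W),\qquad W|_{t=0}=A+z .
\end{equation}
By \cite{Xu}, this equation has a global smooth solution in $L^2_+$, and its flow conserves the mass, $P_+$, the energy $2|\hat W(0)|^2+\frac12\|W\|_4^4$, and the rank of $K_W$. So $K_W$ has rank one and norm one at all times. Lemma \ref{hankel}(b) with $\mu=0$ and the identity $K_W1=\zeta f$ give
\[
W=c+\frac{\zeta^2z}{1-pz},\qquad\lambda:=|\zeta|^2=1-|p|^2,\qquad M=|c|^2+\lambda=A^2+1 .
\]

For $n\ge1$, the $n$th Fourier coefficient of $|W|^2$ is $p^{n-1}(\bar c\zeta^2+\lambda p)$. With $X=\bar c\bar p\zeta^2$, this gives
\[
\tfrac12\big(\|W\|_4^4-M^2\big)=\lambda(|c|^2+|p|^2)+2\Re X,\qquad\int|W|^2W=(M+\lambda)c+\bar p\zeta^2 .
\]
Let $J=A^2-2$. Conservation of energy and the equation for $c$ now yield
\begin{equation}\label{X}
2\Re X=(1-\lambda)(J-2\lambda),\qquad\dot\lambda=-2\Im X .
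\end{equation}
Since $|X|^2=(A^2+1-\lambda)(1-\lambda)\lambda^2$, we obtain
\begin{equation}\label{lam}
\dot\lambda^2=(1-\lambda)\big[4A^2\lambda^2+(1-\lambda)(4J\lambda-J^2)\big].
\end{equation}

Fix a small $\lambda_0>0$. For $\sigma\in[-1,1]$ take $A=(2+\sigma\lambda_0)^{1/2}$, and call the solution $W_\sigma$. For $\lambda_0\le\lambda\le1$, the bracket in \eqref{lam} is at least $(4A^2-5)\lambda^2>0$. At time $0$ we have $\lambda=1$ and $i\partial_t\hat W(2)=A\ne0$. Since $\hat W(2)=\zeta^2p$, it follows that $\lambda<1$ for small $t>0$. By \eqref{lam}, $\lambda$ then decreases strictly and reaches $\lambda_0$ at a finite time $t_\sigma$, with $\dot\lambda(t_\sigma)<0$. In particular $t_\sigma$ is continuous in $\sigma$.

At time $t_\sigma$, \eqref{X} gives $\Im X>0$ and
\[
\frac{\Re X}{|X|}=\frac{\sigma-2}{2\sqrt3}+O(\lambda_0).
\]
By \eqref{xi}, $X$ is a positive multiple of $\xi^2$. So we can choose $\arg\xi=\phi(\sigma)+O(\lambda_0)$. Moreover $d=0$, $a=1$, $|\zeta|^2=\lambda_0$ and $|c|^2=3+O(\lambda_0)$. For small $\lambda_0$, the path $\sigma\mapsto W_\sigma(t_\sigma)$ therefore lies in $\cT_{\delta_1}$, and $\xi$ joins the two cones along it.

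\emph{Step 3: the half-wave equation.} Keep $\lambda_0$ fixed. Let $v_\sigma$ solve \eqref{model} with $\alpha=2$, $\Lambda=2m$ and the same datum as $W_\sigma$. The difference $e=v_\sigma-W_\sigma$ satisfies $e(0)=0$ and
\[
i\partial_te=Le+\big(|v_\sigma|^2v_\sigma-|W_\sigma|^2W_\sigma\big)+\Pi_-(|W_\sigma|^2W_\sigma).
\]
On negative frequencies $L\ge2m$. One integration by parts in time shows that the Duhamel integral of the last term is $O(1/m)$ in $H^1$, uniformly in $\sigma$ and in $t\le t_\sigma$. Since $H^1$ is an algebra, Gronwall's lemma and a continuity argument give $\|e(t_\sigma)\|_{H^1}=O(1/m)$, uniformly in $\sigma$.

For large $m$, the path $\sigma\mapsto v_\sigma(t_\sigma)$ thus satisfies the hypotheses of Proposition \ref{shoot}. So for some $\sigma$,
\[
\|u(t)\|_{H^s}\ge\tfrac13e^{(2s-1)\kappa'(t-t_\sigma)}\qquad\text{for all }t\ge t_\sigma,\ s>\tfrac12 .
\]
On $[0,t_\sigma]$ the norm is at least $\sqrt M$. The datum has real Fourier coefficients, so $u(-t,x)=\ol{u(t,-x)}$, which gives the bound for negative times. Finally, $|A^2-2|\le\lambda_0$. Letting $\lambda_0\to0$ slowly enough as $m\to\infty$ gives $A_m\to\sqrt2$.
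\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume (2000), Part I, 32--56.

\bibitem{BG} H. Brezis and T. Gallou\"et, \emph{Nonlinear Schr\"odinger evolution equations}, Nonlinear Anal. 4 (1980), 677--681.

\bibitem{ChT} X. Chen, \emph{Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930 (2026).

\bibitem{ChL} X. Chen, \emph{Infinite cascades for the cubic nonlinear half-wave equation on the line}, arXiv:2609.27813 (2026).

\bibitem{ChN} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906 (2026).

\bibitem{GG10} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H o equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 761--810.

\bibitem{GGtori} P. G\'erard and S. Grellier, \emph{Invariant tori for the cubic Szeg\H o equation}, Invent. Math. 187 (2012), 707--754.

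\bibitem{GG12} P. G\'erard and S. Grellier, \emph{Effective integrable dynamics for a certain nonlinear wave equation}, Anal. PDE 5 (2012), 1139--1155.

\bibitem{GG17} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H o equation and Hankel operators}, Ast\'erisque 389 (2017).

\bibitem{GLPR} P. G\'erard, E. Lenzmann, O. Pocovnicu and P. Rapha\"el, \emph{A two-soliton with transient turbulent regime for the cubic half-wave equation on the real line}, Ann. PDE 4 (2018), Paper No. 7.

\bibitem{Po} O. Pocovnicu, \emph{First and second order approximations for a nonlinear wave equation}, J. Dynam. Differential Equations 25 (2013), 305--333.

\bibitem{Th} J. Thirouin, \emph{On the growth of Sobolev norms of solutions of the fractional defocusing NLS equation on the circle}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017), 509--531.

\bibitem{Wa} T. Wa\.zewski, \emph{Sur un principe topologique de l'examen de l'allure asymptotique des int\'egrales des \'equations diff\'erentielles ordinaires}, Ann. Soc. Polon. Math. 20 (1947), 279--313.

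\bibitem{Xu} H. Xu, \emph{Large-time blowup for a perturbation of the cubic Szeg\H o equation}, Anal. PDE 7 (2014), 717--731.

\end{thebibliography}
\end{document}
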